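\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\be}{\beta}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[The correlation length of random spanning forests]{On the correlation length of random spanning forests of the square lattice}
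\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a random unrooted spanning forest of a large two-dimensional torus, with weight $\be$ per edge. We prove that its correlation length is $e^{(2\pi/3+o(1))\be}$ as $\be\to\infty$. This is the value predicted by asymptotic freedom in the work of Caracciolo, Jacobsen, Saleur, Sokal and Sportiello. We also determine the connection probabilities at all shorter distances: two vertices at distance $r$ lie in the same tree with probability $(1-\frac{3\log r}{2\pi\be})_+^{2/3}+o(1)$. The proof combines the real-rootedness of a forest enumerator, a homogenization argument for a log-concave random potential, and an inequality obtained by splitting a tree in two.
\end{abstract}

\maketitle

\section{Introduction}
Let $\TT_N=(\ZZ/N\ZZ)^2$ be the Cartesian product of two cycles of length $N$. By a \emph{forest} of a graph we mean an acyclic subgraph containing all the vertices. We write $|F|$ for the number of edges of a forest $F$, and $|T|$ for the number of vertices of a tree $T$. If every edge has weight $\be$ and every tree carries a root of weight $h$, then the forests of $\TT_N$ are counted by a product:
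\begin{equation}\label{eq:rooted}
\sum_F\be^{|F|}\prod_{T\text{ tree of }F}h|T|=\prod_{k}\big(h+\be\la(k)\big),\qquad \la(k)=4-2\cos k_1-2\cos k_2,
\end{equation}
where $k$ ranges over $\frac{2\pi}{N}\TT_N$. This is an instance of the formula for Cartesian products in~\cite[Proposition 6]{Bernardi}, a paper in which Bernardi explains the analogous factorization for the hypercube by an independence property of random rooted forests. No such product formula is known when the roots are optional, that is, for
\begin{equation}\label{eq:unrooted}
Z(h)=\sum_F\be^{|F|}\prod_{T\text{ tree of }F}(1+h|T|).
\end{equation}
The value $Z(0)$ counts unrooted forests, and the probability measure $\PP(F)=\be^{|F|}/Z(0)$ is called the \emph{arboreal gas}. We write $x\lr y$ when $x$ and $y$ are in the same tree, and we let $T_x$ be the tree containing $x$. We denote by $\theta(h)$ the probability that $T_0$ has a root in the ensemble counted by~\eqref{eq:unrooted}.

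Caracciolo, Jacobsen, Saleur, Sokal and Sportiello~\cite{CJSSS} represented the arboreal gas as a nonlinear sigma model. They found that in two dimensions it is perturbatively asymptotically free, like the spin $O(n)$ models considered by Polyakov~\cite{Polyakov}. Their computation predicts that for large $\be$ the connection probabilities decay exponentially on a length scale whose leading order is
$$\xi:=e^{2\pi\be/3}.$$
Bauerschmidt, Crawford, Helmuth and Swan~\cite{BCHS} proved a polynomial upper bound on the connection probabilities, and conjectured a decay rate exponentially small in $\be$~\cite[Conjecture 1.7]{BCHS}. We prove the prediction with its exact constant, and we describe the forest at every smaller scale. Below $|x|$ is the $\ell^\infty$ distance from $x$ to $0$, and $u_+=\max(u,0)$.

\begin{thm}\label{thm:profile}
As $\be\to\infty$, uniformly in $N\geq e^{3\be}$, $x\in\TT_N\setminus\{0\}$ and $0<h\le 1$,
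$$\PP(0\lr x)=\Big(1-\frac{3\log|x|}{2\pi\be}\Big)_+^{2/3}+o(1),\qquad \theta(h)=\Big(1-\frac{3\log(1/h)}{4\pi\be}\Big)_+^{1/3}+o(1).$$
\end{thm}

\begin{thm}\label{thm:length}
For every $\eps>0$ there is $\be_0$ such that, for all $\be\geq\be_0$, $N\geq e^{3\be}$ and $x\in\TT_N$ with $|x|\geq\xi^{1+\eps}$,
$$\exp\big(-|x|/\xi^{1-\eps}\big)\le\PP(0\lr x)\le\exp\big(-|x|/\xi^{1+\eps}\big).$$
Moreover $\xi^{2-\eps}\le\EE|T_0|\le\xi^{2+\eps}$ for all such $\be$ and $N$.
\end{thm}

The situation is different in dimension at least three, where a macroscopic tree appears at large $\be$~\cite{BCH}; see also~\cite{HH}. For the planar spin $O(n)$ models with $n\geq3$, exponential decay was obtained recently (see e.g.~\cite{DHY}), and sharp bounds on the mass are given for $n=4$ in~\cite{OpenAI}. We do not use these results.

In Section~\ref{sec:stable}, we show that~\eqref{eq:unrooted} keeps one feature of~\eqref{eq:rooted}: its zeros are real. A multivariate form of this fact lets us compare the model at $h=0$, under any boundary condition, with the model on the torus at a small positive $h$.

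In Section~\ref{sec:potential}, we prove Theorem~\ref{thm:profile}. For $h>0$ the forest is described by a random electrical network. We show that the logarithm of the conductances is asymptotically Gaussian, with independent increments across scales. Matching upper and lower bounds give the equation $V'=e^{3V}$ for its variance, and $\xi$ is the scale at which the solution blows up.

In Section~\ref{sec:splitting}, we prove Theorem~\ref{thm:length}. The main point is that exponential decay sets in almost as soon as the connection probabilities are small. Section~\ref{sec:conclusion} contains a remark on the zeros of $Z(h)$ and a conjecture.\\

Here is the notation used throughout. A \emph{weighted graph} $G$ is a finite set $U$ with weights $w_{ij}=w_{ji}\geq0$ on the pairs of distinct vertices; loops are discarded and parallel edges are merged by adding their weights. Its Laplacian is $\mathbf L$, and $w(F)$ is the product of the edge weights of $F$. The arboreal gas $\PP_G$ gives to $F$ a probability proportional to $w(F)$. Given root weights $h=(h_x)_{x\in U}\geq0$, consider the forests in which each tree has at most one root, with weight $w(F)\prod_{x\text{ root}}h_x$. In this ensemble we set
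$$g_{xy}(h)=\text{probability that $y\in T_x$ and $T_x$ has no root}.$$
Thus $g_{xy}(0)=\PP_G(x\lr y)$. On the torus the root weights are always constant, and $\theta(h)=1-g_{00}(h)$. Lastly, $\Lambda_r(x)=\{y:|y-x|\le r\}$, and we measure lengths on the logarithmic scale
$$L_s=e^{2\pi\be s},\qquad\text{so that }\xi=L_{1/3}.$$

\section{Stable polynomial approach for the dependence on the roots}\label{sec:stable}
The goal of this section is the following comparison result.

\begin{prop}\label{prop:compare}
\emph{(a)} For every weighted graph and every $\mu\in\RR^U$, the quantity $\mu^Tg(h)\mu$ is nonincreasing in each root weight. On the torus, $|\PP(x\lr y)-g_{xy}(h)|\le\theta(h)$.

\emph{(b)} Let $\be\geq1$, $0<h\le1$ and $2k+1<N$. Suppose that a weighted graph $G$ contains the lattice box $\Lambda_k(x)$, with edge weights $\be$, as an induced subgraph, and that every vertex of this box has weighted degree $4\be$ in $G$. Then for every vertex $y$ outside the box,
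$$\PP_G(x\lr y)\le\theta(h)+4h^{-1}e^{-k\sqrt{h/(13\be)}},$$
where $\theta(h)$ is computed on $\TT_N$.
\end{prop}

When $\mu$ is supported on one vertex, the monotonicity in (a) amounts to the negative correlation of adjacent edges, which is proved in~\cite{Adjacent}. Our proof relies on a determinantal formula coming from the fermionic representation of~\cite{CJSSS,CSS}. A closely related polynomial is shown to be stable by Leake and Li~\cite{LL}.

For a forest $F$, let $\Pi_F$ be the matrix whose columns are the indicator vectors of the trees of $F$. For a $U\times U$ matrix $B$, set $\mZ(B)=\sum_Fw(F)\det(I+\Pi_F^TB\Pi_F)$. Expanding a rank one perturbation of a diagonal matrix gives
\begin{equation}\label{eq:rankone}
\mZ(\diag h+z\mu\mu^T)=\mZ(\diag h)\,\big(1+z\,\mu^Tg(h)\mu\big).
\end{equation}

\begin{lemma}\label{lem:det}
Writing $\partial_i=\partial/\partial d_i$, one has
$$\mZ(B)=\prod_{\{i,j\}}(1-w_{ij}\partial_i\partial_j)\,\det(\mathbf L+I+B+\diag d)\Big|_{d=0}.$$
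\end{lemma}

\begin{proof}
Take Grassmann variables $\bar\gamma_i,\gamma_i$, put $n_i=\bar\gamma_i\gamma_i$, and normalize the Berezin integral by $\int\prod_in_i=1$. Let
$$\delta_{ij}=(\bar\gamma_i-\bar\gamma_j)(\gamma_i-\gamma_j),\qquad f_{ij}=\delta_{ij}-n_in_j=(1-n_i)\delta_{ij}.$$
Since $f_{ij}^2=0$, the right-hand side of the lemma equals
$$\int e^{\bar\gamma^TB\gamma}\prod_i(1+n_i)\prod_{\{i,j\}}(1+w_{ij}f_{ij}).$$
Expand the last product. The differences $\gamma_i-\gamma_j$ along a cycle are linearly dependent, so only forests contribute. If $i$ is a leaf of a forest $F$ and $j$ is its neighbor, then $(1+n_i)f_{ij}=\delta_{ij}$, and integrating over $(\bar\gamma_i,\gamma_i)$ substitutes $(\bar\gamma_j,\gamma_j)$ for it in the other factors. After removing leaves repeatedly, one pair of variables remains per tree, and the integral is $\det(I+\Pi_F^TB\Pi_F)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
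(a) A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary parts. We recall why $1-w\partial_i\partial_j$, for $w\geq0$, preserves the stability of a polynomial $P$ which is affine in $d_i$ and in $d_j$~\cite{LS}. At a point of the product of upper half-planes, the polynomial $P+u(\partial_iP+\partial_jP)+u^2\partial_i\partial_jP$ has no zero with $\im u\geq0$. Hence either $\partial_i\partial_jP=0$, or $P/\partial_i\partial_jP$ is a product of two numbers with negative imaginary parts. In both cases $P\neq w\partial_i\partial_jP$.

Let $J$ be a diagonal matrix with entries in $\{0,1\}$, and let $B=\diag h+\zeta J+z\mu\mu^T$. The determinant in Lemma~\ref{lem:det} is stable in $(\zeta,z,d)$, because a symmetric matrix with positive definite imaginary part is invertible. By Hurwitz's theorem $\mZ(B)$, which is positive at $\zeta=z=0$, is stable in $(\zeta,z)$, and $\mZ(\diag h+\zeta J)$ has only real zeros. By~\eqref{eq:rankone}, the real rational function $\zeta\mapsto\mu^Tg(h+\zeta J\one)\mu$ has nonpositive imaginary part in the upper half-plane. It is therefore nonincreasing on $[0,\infty)$, and its poles are real and simple with positive residues. On the torus, $g(0)-g(h)$ is thus positive semidefinite with diagonal entries $\theta(h)$, which proves (a).

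(b) For $A\subseteq\TT_N$, give the vertices outside $A$ an infinite root weight and those of $A$ the root weight $h$. Equivalently, delete the former and add $\be$ to the root weight of a vertex of $A$ for each of its deleted edges. By Lemma~\ref{lem:det}, the enumerator of this model is
$$Z_A(h)=\sum_{M\text{ matching of }A}(-\be)^{|M|}\det\big(\mathbf L+(1+h)I\big)_{A\setminus M},$$
where the minor is indexed by the unmatched vertices of $A$. In this model $g_{xx}$ equals $r_A(x):=Z_{A\setminus\{x\}}/Z_A$, which is equivalent to $1/h$ at infinity. By the proof of (a),
$$r_A(x)=\int\frac{\nu_A(d\la)}{h+\la}$$
for a probability measure $\nu_A$ on $(0,\infty)$. Now $Z_A(h)$ is the expectation of the determinant of $(\mathbf L+(1+h)I)_A$ after adding $\pm\sqrt\be$ and $\mp\sqrt\be$ to the diagonal at the two ends of each edge of $A$, with independent uniform signs. All these matrices are negative definite for $h<-13\be$. Hence $\nu_A$ is supported in $(0,13\be]$.

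We claim that if $A$ and $A'$ contain $x$ and agree within graph distance $k$ of $x$, then $r_A(x)-r_{A'}(x)=O(h^{-k-1})$ as $h\to\infty$. Isolating the permutation cycle or the matching edge through $x$ gives
$$\frac1{r_A(x)}=h+1+4\be-\sum_Ca_C\,\frac{Z_{A\setminus C}}{Z_{A\setminus\{x\}}},$$
where $C$ ranges over the connected subsets of $A$ strictly containing $\{x\}$, and $a_C$ depends neither on $h$ nor on $A$. The last ratio is a product of $j=|C|-1$ factors $r_{A_i}(x_i)=O(1/h)$, with $x_i$ within distance $j$ of $x$. Replacing $A$ by $A'$ changes it by $O(h^{-k})$: this is trivial if $j>k$, and follows by induction on $k$ otherwise. The claim follows.

Take $A=\TT_N$ and $A'=\Lambda_k(x)$. Then $\nu_A$ and $\nu_{A'}$ have the same moments of order less than $k$. If $P_k$ is the $k$th Chebyshev polynomial, the function
$$\frac1{h+\la}\Big(1-\frac{P_k(1-2\la/(13\be))}{P_k(1+2h/(13\be))}\Big)$$
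is a polynomial in $\la$ of degree less than $k$. Since $P_k(1+2u)\geq\frac12e^{k\sqrt u}$ for $0\le u\le1$, we get $|r_A(x)-r_{A'}(x)|\le4h^{-1}e^{-k\sqrt{h/(13\be)}}$.

Finally, $\PP_G(x\lr y)$ is the value of $1-g_{xx}$ on $G$ when $y$ has infinite root weight and the other root weights vanish. By (a) it is at most $1-r_{A'}(x)$. As $1-r_A(x)=\theta(h)$, this gives (b).
\end{proof}

\section{Random potential approach for the connection probabilities}\label{sec:potential}
In this section the graph is $\TT_N$, with $N\geq e^{3\be}$. For $D\in\RR^{\TT_N}$, let $H$ be the matrix with diagonal $D$, with entries $-\be$ at adjacent pairs, and zero elsewhere. Let $\Ga=H^{-1}$. For $h\geq0$, we give $D$ the probability density proportional to
\begin{equation}\label{eq:density}
(\det H)^{1/2}\exp\Big(-\frac12\sum_xD_x-\frac{h^2}2\one^T\Ga\one\Big)
\end{equation}
on the convex set where $H$ is positive definite. We write $\EE_h$, or simply $\EE$, for the expectation. For $h>0$ we set
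$$\psi=h\Ga\one,\qquad t_x=\log\psi_x.$$
With the exponent $-1/2$ instead of $1/2$, \eqref{eq:density} is the random potential of Sabot, Tarr\`es and Zeng~\cite{STZ}. The field $t$ is the horospherical field of~\cite{BCHS}. We use the variables $D$ because their law is log-concave.

We denote $\nabla_if(x)=\nabla_i^+f(x)=f(x+e_i)-f(x)$ and $\nabla_i^-f(x)=f(x)-f(x-e_i)$. The norms $|\cdot|_p$ and the pairing $\langle\cdot,\cdot\rangle$ refer to sums over the torus, while $\|\cdot\|_p$ is the $L^p$ norm of a random variable. Since $H\psi=h\one$, the quadratic form of $\diag(\psi)H\diag(\psi)$ is
$$\mE(v)=\be\sum_{x,i}\psi_x\psi_{x+e_i}(\nabla_iv(x))^2+h\sum_x\psi_xv(x)^2.$$
For a smooth function $f$ of $t$, let $\mC(f)=\sup_{v\neq0}\big(\sum_xv(x)\,\partial f/\partial t_x\big)^2/\mE(v)$.

\begin{lemma}\label{lem:basic}
For $h\geq0$ one has $\EE\,\Ga_{xy}=g_{xy}(h)$. For $h>0$ the following hold.
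\begin{enumerate}
\item[(i)] $\EE\psi_x=\theta(h)$, $\ \EE\psi_x^m=\EE\psi_x^{3-m}$ for all real $m$, and $g_{xy}(h)=\EE[\psi_x^2\psi_y-\psi_x\psi_y]$. Also $\EE_1\psi_x^{-4}\le K_0$ for an absolute constant $K_0$.
\item[(ii)] The distribution function of $t_x$ is log-concave.
\item[(iii)] $\Var f\le\EE\,\mC(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following identity, proved in~\cite{STZ} for $h=0$ and in~\cite{SZ,LW} in general: for every vector $\vartheta$ with positive entries,
$$\int_{H\succ0}\exp\Big(-\frac12\vartheta^TH\vartheta-\frac{h^2}2\one^T\Ga\one\Big)\frac{dD}{\sqrt{\det H}}=\prod_x\frac{\sqrt{2\pi}\,e^{-h\vartheta_x}}{\vartheta_x}.$$
Let $\EE'$ be the expectation under the normalized integrand for $\vartheta=\one$. Taking $\vartheta_x=\sqrt{1+2l_x}$ gives, modulo the squares $l_x^2$,
$$\EE'e^{-\langle l,D\rangle}=\exp\Big(-(1+h+4\be)\sum_xl_x-\be\sum_{\{x,y\}\text{ edge}}l_xl_y\Big).$$
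Since $\det(H+B)$ is affine in each $D_x$, Lemma~\ref{lem:det} gives $\EE'\det(H+B)=\mZ(hI+B)$. Hence $\EE\det(I+\Ga B)=\mZ(hI+B)/\mZ(hI)$, and~\eqref{eq:rankone} gives $\EE\,\Ga=g(h)$.

(i) Condition on $(D_z)_{z\neq x}$. Taking the Schur complement at $x$ shows that $\psi_x=\eta\Ga_{xx}$, $\Ga_{xy}=u\Ga_{xx}$ and $\psi_y=u'+u\psi_x$, where $\eta\geq h$, $u$ and $u'$ do not depend on $D_x$. It also shows that $\gamma=1/\Ga_{xx}$ has density proportional to $\gamma^{1/2}e^{-\gamma/2-\eta^2/(2\gamma)}$. So $t_x$ has density proportional to $e^{-3t/2-\eta\cosh t}$. The conditional moments of $\psi_x$ are thus symmetric under $m\mapsto3-m$, and bounded uniformly in $\eta\geq1$. The first two are equal to the Bessel ratio $K_{1/2}(\eta)/K_{3/2}(\eta)=\eta/(1+\eta)$, and the third is $1$. Therefore $\psi_x+\Ga_{xx}$ has conditional mean $1$, while $(\psi_x^2-\psi_x)\psi_y$ and $\Ga_{xy}$ both have conditional mean $u/(1+\eta)$.

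(ii) and (iii). The Hessian of minus the logarithm of~\eqref{eq:density} is $\psi_x\Ga_{xy}\psi_y+\frac12\Ga_{xy}^2$, a sum of two positive definite matrices. Also
\begin{equation}\label{eq:walks}
\Ga_{xy}=\sum_{\text{walks }x=x_0,\ldots,x_n=y}\frac{\be^n}{D_{x_0}\cdots D_{x_n}},
\end{equation}
so $\psi_x$ is a sum of log-convex functions of $D$, and $t_x$ is convex. Pr\'ekopa's theorem~\cite{Prekopa}, that marginals of log-concave functions are log-concave, gives (ii).

The Brascamp--Lieb inequality~\cite{BL} bounds the variance of $f$ under a density $e^{-\Phi}$, with $\Phi$ strictly convex, by the mean of $f'^T(\Phi'')^{-1}f'$. Here $\Phi''\succeq\Psi\Ga\Psi$ with $\Psi=\diag\psi$, and $\partial f/\partial D=-\Psi\Ga\Psi^{-1}\partial f/\partial t$. The bound is therefore at most the mean of $(\partial f/\partial t)^T(\Psi H\Psi)^{-1}\partial f/\partial t=\mC(f)$.
\end{proof}

From now on we consider sequences of parameters $(\be,N,h,y)$ with $\be\to\infty$, $0<h\le1$ and $y\in\TT_N$, and we omit the index of the sequence. We say that the sequence has \emph{height} $S$ if $\log(1/h)/(4\pi\be)\to S$. For instance $h=L_S^{-2}$ has height $S$. The central result of this section is the following.

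\begin{thm}\label{thm:gauss}
Let $V_*(s)=-\frac13\log(1-3s)$. Along a sequence of height $S<1/3$, the variable $t_0$ converges in law, and with all its exponential moments, to a Gaussian variable of mean $-\frac32V_*(S)$ and variance $V_*(S)$. If $\log|y|/(2\pi\be)\to s<S$, then $(t_0,t_y)$ converges in the same sense to a Gaussian pair with covariance $V_*(S)-V_*(s)$.
\end{thm}

We first deduce Theorem~\ref{thm:profile}. By Lemma~\ref{lem:basic}(i), whenever $(t_0,t_y)$ converges with its exponential moments to a Gaussian pair with means $-\frac32V$, variances $V$ and covariance $W$,
\begin{equation}\label{eq:limits}
\theta(h)\to e^{-V},\qquad g_{0y}(h)\to e^{-2V}(e^{2W}-e^W).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
It suffices to consider sequences having a height in $[0,\infty]$ and such that $\log|x|/(2\pi\be)\to s\in[0,\infty]$. The formula for $\theta$ follows from~\eqref{eq:limits} for heights less than $1/3$, and then for all heights because $\theta$ is nondecreasing.

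If $s<1/3$, take $s<S<1/3$ and $h=L_S^{-2}$. Then $g_{0x}(h)\to e^{-2V_*(s)}-e^{-V_*(s)-V_*(S)}$. By Proposition~\ref{prop:compare}(a), every limit point of $\PP(0\lr x)$ is within $2(1-3S)^{1/3}$ of $(1-3s)^{2/3}$. If $s\geq1/3$, take $S<S'<1/3$ and apply Proposition~\ref{prop:compare}(b) with $h=L_S^{-2}$ and $k=\lfloor L_{S'}\rfloor$. This gives $\PP(0\lr x)\le(1-3S)^{1/3}+o(1)$. In both cases we let $S\uparrow1/3$.
\end{proof}

It remains to prove Theorem~\ref{thm:gauss}. We call a sequence of height $S<1/3$ \emph{regular} if there is a constant $K$ such that
$$\EE_{h'}\psi_0^{-4}\le K\qquad\text{for all }h'\in[h,1].$$
We prove the theorem for regular sequences, and then use the result to show that all sequences are eventually regular. Constants $C$ may depend on $K$ and on any quantity fixed before taking the limit, but not on the term of the sequence.

\medskip\noindent\textbf{Decomposition into scales.}
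If the differential of $f$ is $v\mapsto\langle j,\nabla v\rangle$ for a possibly random vector field $j$, then by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:thomson}
\mC(f)\le\frac1\be\sum_{x,i}\frac{j_i(x)^2}{\psi_x\psi_{x+e_i}}.
\end{equation}
For deterministic $j$, the variable $f=\langle j,\nabla t\rangle$ is centered by translation invariance. Lemma~\ref{lem:basic}(iii) gives $\EE f^p\le(\EE f^{p/2})^2+\frac{p^2}4\EE[f^{p-2}\mC(f)]$. By H\"older's inequality and induction on $p=2,4,8,\ldots$,
\begin{equation}\label{eq:Lp}
\|\langle j,\nabla t\rangle\|_p\le C_p\,\|\psi_0^{-1}\|_p\,|j|_2/\sqrt\be.
\end{equation}
Let $\sigma(k)=\sum_x\Cov(t_0,t_x)e^{-ik\cdot x}\geq0$. Apply Lemma~\ref{lem:basic}(iii) to the real and imaginary parts of a Fourier coefficient of $t$, keeping either term of $\mE$. Along a regular sequence this gives
\begin{equation}\label{eq:spectral}
\sigma(k)\le\frac{C}{h+\be\la(k)}.
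\end{equation}

Let $q_u$ be the heat kernel of the torus, with Fourier transform $e^{-u\la(k)}$. For $1\le u\le N^2$ it satisfies the standard estimates $|\nabla^mq_u|_2\le Cu^{-(m+1)/2}$ for $m\le2$, $|\nabla q_u|_1\le Cu^{-1/2}$, $q_u(y)\le C|y|^{-2}$ and $q_u(0)=\frac1{4\pi u}+O(u^{-2}+N^{-2})$. For $0\le a\le b\le S$ and $i,j\in\{1,2\}$, define
$$\kappa^{a,b}_j=\int_{L_a^2}^{L_b^2}\nabla_j^-q_u\,du,\qquad\chi^{a,b}_j=-\kappa_j^{a,b}*t,\qquad Q^{a,b}_{ij}=\nabla_i\chi_j^{a,b}.$$
The trace $Y^{a,b}=\tr Q^{a,b}=(q_{L_a^2}-q_{L_b^2})*t$ is the part of $t$ between the scales $L_a$ and $L_b$. With $A=L_a^2$ and $B=L_b^2$, Plancherel's formula gives
$$\langle\kappa^{a,b},\kappa^{a,b}(\cdot-y)\rangle=\int_{2A}^{A+B}q_u(y)\,du-\int_{A+B}^{2B}q_u(y)\,du.$$
Consequently,
\begin{equation}\label{eq:kappa}
\begin{gathered}
|\kappa^{a,b}|_2^2=\be(b-a)+O(1),\qquad|\kappa^{a,b}|_1\le CL_b,\qquad|\nabla\kappa^{a,b}|_2\le C/L_a,\\
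\langle\kappa^{a,b},\kappa^{a,b}(\cdot-y)\rangle=O(1)\quad\text{if }|y|\geq L_b.
\end{gathered}
\end{equation}
By~\eqref{eq:Lp}, for $p=4$, and for any power of two such that $\EE\psi_0^{-p}$ stays bounded,
\begin{equation}\label{eq:Q}
\|Q^{a,b}(x)\|_p^2\le C\Big(b-a+\frac1\be\Big),\quad\|\nabla Q^{a,b}(x)\|_p\le\frac C{L_a\sqrt\be},\quad\|\chi^{a,b}(x)\|_p\le\frac{CL_b}{\sqrt\be}.
\end{equation}

\begin{lemma}\label{lem:increments}
Every regular sequence of height $S$ has a subsequence along which the following hold.
\begin{enumerate}
\item[(a)] The finite-dimensional laws of $(Q^{0,s}(0),Q^{0,s}(y))_{0\le s\le S}$ converge to those of a centered Gaussian process with independent increments. The function $V(s)=\lim\Var Y^{0,s}(0)$ is nondecreasing and Lipschitz.
\item[(b)] $t_x-Y^{0,S}(x)\to-\frac32V(S)$ in probability, and $\limsup\EE\psi_0^m<\infty$ for all real $m$.
\item[(c)] For $b<S$, replacing $h$ by $L_b^{-2}$ gives a regular sequence of height $b$ which satisfies \emph{(a)} and \emph{(b)}, with the same limiting process restricted to $[0,b]$.
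\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a bounded smooth function, with bounded gradient, of finitely many of the matrices $Q^{0,s}(0)$ and $Q^{0,s}(y)$ with $s\le b$. Let $\bar f$ be the average of its translates by the elements of a set $\Lambda$. Then~\eqref{eq:thomson} applies to $\bar f$ with a field bounded pointwise by $|\Lambda|^{-1}\one_\Lambda*j_0$, where $j_0$ is deterministic and $|j_0|_1\le CL_b$. By Young's inequality,
\begin{equation}\label{eq:average}
\Var\bar f\le\frac{CL_b^2}{\be|\Lambda|}.
\end{equation}

(a) By the first bound in~\eqref{eq:Q} and a diagonal argument, we can assume that the finite-dimensional laws converge, together with their first two moments. Let $f'$ be a bounded Lipschitz function of $(Q^{b,c}(0),Q^{b,c}(y))$, and take $\Lambda=\Lambda_{L_b}(0)$. By the second bound in~\eqref{eq:Q}, translating $f'$ by an element of $\Lambda$ changes it by $O(\be^{-1/2})$ in $L^2$. Translation invariance and~\eqref{eq:average} give
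$$\EE[ff']=\EE[\bar ff']+o(1)=\EE f\,\EE f'+o(1).$$
So the limit has independent increments. Its increment on $[a,b]$ is centered, with fourth moment at most $C(b-a)^2$. Thus $V$ is Lipschitz, and Lyapunov's central limit theorem applied to fine partitions shows that the increments are Gaussian.

(b) We have $t-Y^{0,S}=(t-q_1*t)+q_{L_S^2}*t$. By~\eqref{eq:spectral}, the first term has variance $O(1/\be)$ and the second has variance at most
$$C\int_0^\infty e^{-hu}q_{2L_S^2+\be u}(0)\,du\le\frac C\be\log\Big(1+\frac\be{hL_S^2}\Big)+\frac C{hN^2}=o(1).$$
The mean $\EE t_0$ is bounded, since $\EE\psi_0\le1$ and $\EE\psi_0^{-4}\le K$. Consider any subsequence along which it has a limit $\bar t$. Then $t_0$ converges to a Gaussian variable with mean $\bar t$ and variance $V(S)$, possibly zero. Given $m>0$, we can therefore fix $u_1<u_2$ such that the logarithm of the distribution function of $t_0$ eventually has slope at least $m+1$ between $u_1$ and $u_2$. By Lemma~\ref{lem:basic}(ii), the probability that $t_0\le u$ is then at most $e^{(m+1)(u-u_1)}$ for all $u\le u_1$. So all negative moments of $\psi_0$ stay bounded, and by Lemma~\ref{lem:basic}(i) so do the positive ones. Passing to the limit in $\EE\psi_0=\EE\psi_0^2$ gives $\bar t=-\frac32V(S)$.

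(c) The field $\nabla t$ depends on $D$ but not on $h$. Taking $\Lambda=\TT_N$ and differentiating~\eqref{eq:density}, we get $\partial_h\EE_hf=-\Cov(\bar f,\sum_x\psi_x)$. By Lemma~\ref{lem:basic}, $\Var\sum_x\psi_x\le\EE\,\one^T\Ga\one\le N^2/h$. The bound~\eqref{eq:average} holds at every $h'\in[h,1]$ by regularity. Hence
$$|\EE_{L_b^{-2}}f-\EE_hf|\le\int_h^{L_b^{-2}}\frac{CL_b}{\sqrt{\be h'}}\,dh'\le\frac C{\sqrt\be}.$$
So the limiting process is the same on $[0,b]$, and the proof of (b) applies to the new sequence.
\end{proof}

\medskip\noindent\textbf{Homogenization.}
We next show that the fluctuations of $t$ below a given scale have asymptotically no effect on the conductivity of the network $\mE$. This is a form of the geometric mean rule for isotropic planar media~\cite{Dykhne}. Set $c_i^+(x)=\psi_x\psi_{x+e_i}$ and $c_i^-(x)=1/c^+_{3-i}(x)$.

\begin{lemma}\label{lem:homog}
Consider a regular sequence satisfying \emph{(a)} and \emph{(b)} above. Fix $a\in[0,S]$, $\eps>0$ and a sign $\pm$. For large $\be$, and for every deterministic vector field $\alpha$, there is a random function $\varphi$ with $\|\varphi(x)\|_4\le CL_a|\alpha(x)|$ such that
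$$\EE\sum_{x,i}c_i^\pm(\alpha_i+\nabla_i^\pm\varphi)^2\le\Big(e^{\mp3V(S)+2(V(S)-V(a))}+\eps\Big)|\alpha|_2^2+CL_a^2|\nabla\alpha|_2^2.$$
\end{lemma}

\begin{proof}
We start with the sign $+$. Fix an integer $m$ and let $s_l=la/m$. Denote by $Q_l,Y_l,\chi_l$ the fields attached to the interval $[s_{l-1},s_l]$, and put $v_l=V(s_l)-V(s_{l-1})$. Define pointwise
$$\alpha^{(m)}=\alpha,\qquad\alpha^{(l-1)}=(I-2Q_l)\alpha^{(l)},\qquad\varphi=-2\sum_{l=1}^m\chi_l\cdot\alpha^{(l)}.$$
The discrete product rule gives
$$\alpha_i(x)+\nabla_i\varphi(x)=\alpha_i^{(0)}(x)-2\sum_l\chi_l(x+e_i)\cdot\nabla_i\alpha^{(l)}(x).$$
The bounds~\eqref{eq:Q} now hold for all $p$, which gives the bound on $\varphi$. Moreover $\chi_l$ involves scales below $L_{s_l}$, whereas $\alpha^{(l)}$ involves only $\alpha$ and scales above $L_{s_l}$. So the last sum has $L^4$ norm at most $C(|\alpha(x)|/\be+L_a|\nabla\alpha(x)|)$.

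We have $\alpha^{(0)}=M\alpha$ with $M=(I-2Q_1)\cdots(I-2Q_m)$, and the matrix $\EE[M^T\diag(c^+)M]$ does not depend on $x$. Since $\nabla t(x)\to0$ in probability and all moments are bounded, its limit is the Gaussian expectation of $e^{2t}M^TM$, where $t=-\frac32V(S)+Y^{a,S}+\sum_lY_l$.

To compute it, note that the Fourier multiplier of $Q_l$ is that of $Y_l$ times the rank one orthogonal projection with entries $(e^{ik_j}-1)(e^{-ik_{j'}}-1)/\la(k)$. The average of this projection over the symmetries of the square is $\frac12I+O(\la(k))$, and $\sigma$ is invariant under these symmetries. By~\eqref{eq:spectral}, in the limit,
$$\EE[Y_lQ_l]=\EE[Q_l^TQ_l]=\EE[Q_lQ_l^T]=\tfrac12v_lI.$$
Tilting the Gaussian law by $e^{2Y_l}$ shifts $Q_l$ by $v_lI$. Hence, in the limit,
$$\EE\big[e^{2Y_l}(I-2Q_l)^T(I-2Q_l)\big]=e^{2v_l}\big((1-2v_l)^2+2v_l\big)I,$$
and this scalar is at most $e^{4v_l^2}$. We integrate the independent matrices $Q_1,\ldots,Q_m$ in this order. The limit of $\EE[M^T\diag(c^+)M]$ is then a scalar not exceeding
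$$\exp\Big(-3V(S)+2(V(S)-V(a))+4\sum_lv_l^2\Big).$$
Since $\sum_lv_l^2\le C/m$, taking $m$ large proves the lemma for the sign $+$.

For the sign $-$, replace $\chi_j$ by $\int\nabla_j^+q_u*t\,du$, on the same intervals. Its backward gradient is $-Q^T$, whose trace is $-Y$. The same computation applies with $e^{-2t}$ in place of $e^{2t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
We first take a regular sequence, and pass to a subsequence as in Lemma~\ref{lem:increments}. Fix $0\le a<b<S$ and put $\Delta=V(b)-V(a)$. We bound $\Delta$ from both sides. By Lemma~\ref{lem:increments}(c), we may do so at $h=L_b^{-2}$.

\emph{Upper bound.} We have $Y^{a,b}(0)=\langle j,\nabla t\rangle$ with $j(x)=-\kappa^{a,b}(-x)$. Adding $(\nabla_2^-\varphi,-\nabla_1^-\varphi)$ to $j$ does not change its pairing with gradients. We apply Lemma~\ref{lem:homog} with the sign $-$ to $\alpha=(-j_2,j_1)$, and insert the modified field in~\eqref{eq:thomson}. By~\eqref{eq:kappa},
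\begin{equation}\label{eq:upper}
\Delta\le(b-a)\,e^{3V(b)+2\Delta}.
\end{equation}

\emph{Lower bound.} Let $a<a'<b'<b$, and let $\zeta$ be a smooth function equal to $1$ on $(-\infty,a']$ and to $0$ on $[b',\infty)$. Set $v(x)=\zeta(\log r/(2\pi\be))$, where $r$ is the Euclidean norm of $x$. Then
$$\be|\nabla v|_2^2\to\int\zeta'^2,\qquad\be L_a^2|\nabla\nabla v|_2^2\to0.$$
Apply Lemma~\ref{lem:homog} with the sign $+$ to $\alpha=\nabla v$. The function $v+\varphi$ equals $1$ on $\Lambda_{L_a}(0)$, is bounded in $L^4$, and is supported on $O(L_{b'}^2)=o(1/h)$ vertices. Therefore
$$\limsup\EE\,\mE(v+\varphi)\le\big(e^{-3V(b)+2\Delta}+\eps\big)\int\zeta'^2.$$
Let $\mu$ be the uniform probability vector on $\Lambda_{L_a}(0)$. Then
$$\langle\mu,\psi\rangle^2=\langle\mu,\psi(v+\varphi)\rangle^2\le(\mu^T\Ga\mu)\,\mE(v+\varphi),$$
so that $\theta(h)^2\le(\mu^Tg\mu)\,\EE\,\mE(v+\varphi)$. We have $\theta(h)\to e^{-V(b)}$, and $\int\zeta'^2$ can be taken arbitrarily close to $1/(b-a)$. Hence
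$$\liminf\mu^Tg\mu\geq(b-a)\,e^{V(b)-2\Delta}.$$

To relate $\mu^Tg\mu$ to $\Delta$, let $W_0(z)=\EE[Y^{0,a}(0)Y^{0,a}(z)]$. By~\eqref{eq:spectral}, its Fourier transform is at most $C\be^{-1}\min(L_a^2,1/\la(k))$, so $|W_0|_2^2\le CL_a^2/\be^2$. Thus $|W_0|\le\be^{-1/2}$ outside a set of $\mu*\mu$-measure $O(1/\be)$. Since $0\le g\le1$, we can choose a vertex $z$ with $W_0(z)\to0$ and $g_{0z}\geq\mu^Tg\mu-o(1)$. Apply Lemma~\ref{lem:increments} with $z$ in place of $y$. Along a further subsequence, $(t_0,t_z)$ is asymptotically Gaussian. Its covariance $W$ comes only from the scales in $[a,b]$, so $W\le\Delta$, and $e^{2W}-e^W\le e^{2\Delta}-e^\Delta$. Now~\eqref{eq:limits} gives
\begin{equation}\label{eq:lower}
e^{2\Delta}-e^\Delta\geq(b-a)\,e^{3V(b)-2\Delta}.
\end{equation}

\emph{Identification of the limit.} As $V$ is Lipschitz, \eqref{eq:upper} and~\eqref{eq:lower} give
$$V(b)-V(a)=(b-a)e^{3V(b)}+O((b-a)^2).$$
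Therefore $V'=e^{3V}$, and since $V(0)=0$ we obtain $V=V_*$ on $[0,S]$.

Suppose now that $\log|y|/(2\pi\be)\to s<S$. For $a<b<s$, let $W^{a,b}$ be the limiting covariance of $Y^{a,b}(0)$ and $Y^{a,b}(y)$. We repeat the proof of~\eqref{eq:upper} for $Y^{a,b}(0)\pm Y^{a,b}(y)$, using the last estimate in~\eqref{eq:kappa}. This gives $\Delta\pm W^{a,b}\le(b-a)e^{3V(b)+2\Delta}$, so $W^{a,b}=O((b-a)^2)$. Since $W^{a,b}$ is additive over adjacent intervals, it vanishes. For $s<b<S$, the second bound in~\eqref{eq:Q} shows that $Y^{b,S}(y)-Y^{b,S}(0)\to0$. By continuity of $V$, the limiting covariance of $t_0$ and $t_y$ is $V_*(S)-V_*(s)$. These limits do not depend on the subsequence, so the theorem holds for regular sequences. In particular,
\begin{equation}\label{eq:bootstrap}
\EE\psi_0^{-4}\to e^{14V_*(S)}=(1-3S)^{-14/3}.
\end{equation}

\emph{Regularity.} Fix $S_1<1/3$ and $K>\max(K_0,(1-3S_1)^{-14/3})$. Suppose that, along some sequence with $\be\to\infty$, there is $h\in[L_{S_1}^{-2},1]$ such that $\EE_h\psi_0^{-4}\geq K$. This moment is continuous in $h$ and less than $K$ at $h=1$. At the largest such $h$ it is therefore equal to $K$. These values of $h$ have a regular subsequence of height at most $S_1$, which contradicts~\eqref{eq:bootstrap}. So every sequence of height less than $1/3$ is regular from some term on.
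\end{proof}

\section{Tree splitting approach for the correlation length}\label{sec:splitting}
For integers $0\le r<R$, let $A(r,R)$ be the subgraph of $\ZZ^2$ induced by the vertices with $r\le|x|\le R$. A \emph{boundary condition} is a partition of the vertices with $|x|\in\{r,R\}$. It defines an arboreal gas, on the graph obtained by identifying the vertices of each class. We view its edges in $A(r,R)$, before identification, and call \emph{pieces} the connected components that they form. A piece is \emph{crossing} if it meets both $\{|x|=r\}$ and $\{|x|=R\}$.

Let $n(r,R)$ be the maximum, over boundary conditions, of the expected number of crossing pieces, and let $n(R)=n(0,R)$. Given the edges outside a smaller annulus or box, the edges inside it form an arboreal gas with some boundary condition. We refer to this as the \emph{Markov property}. It shows in particular that $n(R)$ is nonincreasing.

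\begin{prop}\label{prop:onearm}
For every $\eps>0$ and all large $\be$, there is a positive integer $\ell\le\xi^{1+\eps}$ such that $n(\ell)\le e^{-10\be}$.
\end{prop}

Let us see first how this implies our second theorem.

\begin{proof}[Proof of Theorem~\ref{thm:length}]
We may assume $\eps\le1/10$. Take $\ell\le\xi^{1+\eps/2}$ as in Proposition~\ref{prop:onearm}. If $0\lr x$, the forest contains a path from $0$ to distance $R=\lfloor|x|/2\rfloor$, and the box $\Lambda_{R+3\ell}(0)$ embeds in the torus. Tile the plane by $\ell\times\ell$ squares. Call a square \emph{active} if it contains a vertex $z$ which is joined inside $\Lambda_\ell(z)$ to distance $\ell$ from $z$.

The path provides a self-avoiding chain of $k=\lfloor R/\ell\rfloor$ active squares, starting at the square of $0$. There are at most $4^k$ chains. In each of them, at least $k/16$ squares have pairwise disjoint $\ell$-neighborhoods. Given the edges outside its neighborhood, a square is active with probability at most $\ell^2n(\ell)\le e^{-5\be}$. Hence $\PP(0\lr x)\le4^ke^{-5\be k/16}\le e^{-k}$, which gives the upper bound.

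For the lower bound we use the density~\eqref{eq:density} at $h=0$. As in the proof of Lemma~\ref{lem:basic}, $1/\Ga_{00}$ is independent of $(D_z)_{z\neq0}$, and now has density proportional to $\gamma^{1/2}e^{-\gamma/2}$. Thus $\EE\,\Ga_{00}=1$ and $\EE\log\Ga_{00}\geq-\log3$. By~\eqref{eq:walks}, $\Ga_{xy}\Ga_{zz}\geq\Ga_{xz}\Ga_{zy}$. So the translation invariant function
$$d(x,y)=-\EE\log\frac{\Ga_{xy}}{\sqrt{\Ga_{xx}\Ga_{yy}}}$$
satisfies the triangle inequality. Also $\PP(0\lr x)=\EE\,\Ga_{0x}\geq\frac13e^{-d(0,x)}$, by Jensen's inequality.

Let $0<|z|\le\xi^{1-\eps/2}$ and $u=\log(\Ga_{0z}/\Ga_{00})$. Then $e^u$ is a sum over walks from $z$ stopped at $0$, so $u$ is a convex function of $D$ which does not involve $D_0$. By independence, $\EE e^u=\PP(0\lr z)$ and $\EE e^{2u}=\EE[\Ga_{0z}^2/\Ga_{00}]\le\EE\,\Ga_{zz}=1$. Theorem~\ref{thm:profile} gives $\EE e^u\geq c$, with $c>0$ depending only on $\eps$. By the Paley--Zygmund and Markov inequalities, the distribution function of $u$ is at most $1-c^2/4$ at $\log(c/3)$, and at least $1-c^2/8$ at $\frac12\log(8/c^2)$. It is log-concave by Pr\'ekopa's theorem. Thus $u$ has an exponential lower tail, with constants depending only on $\eps$, and $d(0,z)=-\EE u\le C$. The triangle inequality now gives $d(0,x)\le C(1+|x|/\xi^{1-\eps/2})$, which proves the lower bound.

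Finally $\EE|T_0|=\sum_x\PP(0\lr x)$. Its lower bound follows from Theorem~\ref{thm:profile}, and its upper bound from the exponential estimate applied with $\eps/3$.
\end{proof}

We now turn to Proposition~\ref{prop:onearm}, and assume $\be\geq1$. Let
$$\rho(r,R)=\sum_{k=r}^{R-1}\frac1{\be(8k+4)}.$$
Fix $r_1<r_2<r_3<r_4$. Let $v(x)=\rho(r_2,|x|)/\rho(r_2,r_3)$ for $r_2\le|x|\le r_3$, extended by $0$ inside and by $1$ outside. For a set $S$ of vertices, let $\mE_S=\be\sum(v(x)-v(y))^2$, the sum being over the lattice edges with both ends in $S$. There are $8k+4$ edges between $\{|x|=k\}$ and $\{|x|=k+1\}$, so $\mE_{\ZZ^2}=1/\rho(r_2,r_3)$.

\begin{lemma}\label{lem:split}
Fix a boundary condition on $A(r_1,r_4)$, and let $X$ be the number of crossing pieces. Let $X_1$ and $X_2$ be the numbers of crossing pieces of the restrictions to $A(r_1,r_2)$ and $A(r_3,r_4)$. Then
$$(\EE X)^2\le\EE\Big[\sum_{S\text{ crossing}}\mE_S\Big]\cdot\EE\big[\min(X_1X_2,\,6X_1+6X_2)\big].$$
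\end{lemma}

\begin{proof}
Let $\tau(S)$ be the total weight of the spanning trees of the subgraph induced by $S$. For a partition $S=T\sqcup T'$, let $\Phi(T,T')=\be\sum(v(y)-v(x))$, the sum being over the edges $\{x,y\}$ with $x\in T$ and $y\in T'$. For $a,b\in S$,
$$\sum_{T\ni a,\ T'\ni b}\tau(T)\tau(T')\,\Phi(T,T')=\tau(S)\,(v(b)-v(a)).$$
Indeed, the left-hand side counts spanning trees of $S$ with a marked edge on the path from $a$ to $b$, and the increments of $v$ telescope. Expanding one factor $\Phi$ and applying this identity to the two ends of each edge, we also get
$$\sum_{\{T,T'\}}\tau(T)\tau(T')\,\Phi(T,T')^2=\tau(S)\,\mE_S.$$
If $S$ is crossing, choose $a,b\in S$ with $|a|=r_1$ and $|b|=r_4$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:split}
\frac{\tau(S)}{\mE_S}\le\sum_{T\ni a,\ T'\ni b,\ \Phi(T,T')\neq0}\tau(T)\tau(T').
\end{equation}

The probability of a partition into pieces is proportional to the product of the $\tau(S)$ if the partition creates no cycle with the boundary condition, and is zero otherwise. Splitting a piece cannot create such a cycle. Summing~\eqref{eq:split}, we find that $\EE\sum_{S\text{ crossing}}1/\mE_S$ is at most the expected number of ordered pairs $(T,T')$ of distinct pieces such that $T$ meets $\{|x|=r_1\}$, $T'$ meets $\{|x|=r_4\}$ and $\Phi(T,T')\neq0$.

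In such a pair, $T$ and $T'$ are adjacent and both meet $A(r_2,r_3)$. So there are at most $X_1$ choices for $T$ and $X_2$ choices for $T'$. The adjacency graph of these pieces is planar, so there are also at most $6(X_1+X_2)$ ordered pairs. A last application of the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem:crossings}
For all $r<R$, one has $n(r,R)\le300/\rho(r,R)$.
\end{lemma}

\begin{proof}
Fix $R_0$, and let $M$ be the maximum of $n(r,R)\rho(r,R)$ over $r<R\le R_0$. Consider a pair attaining it, and write $\rho=\rho(r,R)$. If the first term of the sum defining $\rho$ exceeds $\rho/10$, then $n(r,R)\le8r+4\le10/\rho$ and $M\le10$. Otherwise all the terms are at most $\rho/10$, and we can cut the sum into three consecutive parts, each at least $\rho/5$. Lemma~\ref{lem:split} and the Markov property give
$$n(r,R)^2\le\frac5\rho\cdot12\cdot\frac{5M}\rho,$$
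that is, $M^2\le300M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:onearm}]
Let $\ell\geq1$ and $m\geq3$ be integers. Let $p(\ell,m)$ be the maximal probability that $0$ and $x$ are in the same piece, over all boundary conditions on $A(0,m^3\ell)$ and all $x$ with $m\ell\le|x|\le m^2\ell$. We apply Lemma~\ref{lem:split} to the radii $0,m\ell,m^2\ell,m^3\ell$. A crossing piece contains $0$, so the first factor is at most $p(\ell,m)/\rho(m\ell,m^2\ell)$. By the Markov property, the second is at most $n(\ell)\,n(m^2\ell,m^3\ell)$. Since $\rho(r,mr)\geq\log m/(12\be)$ for $r\geq1$, Lemma~\ref{lem:crossings} gives
\begin{equation}\label{eq:recursion}
n(m^3\ell)\le\frac{C_0\be}{\log m}\sqrt{n(\ell)\,p(\ell,m)}
\end{equation}
for an absolute constant $C_0$. Applying the Markov property to the disjoint boxes $\Lambda_\ell(0)$ and $\Lambda_\ell(x)$, we also have $p(\ell,m)\le n(\ell)^2$.

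Fix $\delta>0$. Choose $\eps_0\in(0,1)$ so small that the numbers $\eps_k=\eps_0^{(5/4)^k}$ satisfy $C_0\sum_k\eps_k^{1/4}\le\delta$. Take first $\ell=\lceil\xi\rceil$ and $m=\lceil e^{\delta\be}\rceil$. For every $S<1/3$, Proposition~\ref{prop:compare}(b), applied to $\Lambda_\ell(x)$ with $h=L_S^{-2}$, and Theorem~\ref{thm:profile} give $p(\ell,m)\le(1-3S)^{1/3}+o(1)$. So $p(\ell,m)\to0$. By~\eqref{eq:recursion}, the integer $\ell_0=m^3\ell$ satisfies $n(\ell_0)\le\eps_0$ for large $\be$.

Now let $m_k=3\lceil\exp(C_0\be\eps_k^{1/4})\rceil$ and $\ell_{k+1}=m_k^3\ell_k$. If $n(\ell_k)\le\eps_k$, then~\eqref{eq:recursion} gives $n(\ell_{k+1})\le\eps_k^{-1/4}\eps_k^{3/2}=\eps_{k+1}$. For some $k=O(\log\be)$ we have $\eps_k\le e^{-10\be}$, while
$$\log\ell_k\le\log\xi+6\delta\be+O(\log\be).$$
Taking $\delta$ small in terms of $\eps$ finishes the proof.
\end{proof}

\section{Further remarks and a conjecture}\label{sec:conclusion}

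\noindent\textbf{The zeros of the forest enumerator.}\\
Section~\ref{sec:stable} shows that, for $\be\geq1$, the enumerator~\eqref{eq:unrooted} factors as $Z(h)=\prod_{i=1}^{N^2}(h+\la_i)$ with $0<\la_i\le13\be$. Since $1-\theta(h)=N^{-2}Z'(h)/Z(h)$ and $\theta(0)=0$, the weights $1/(N^2\la_i)$ sum to one, and $\theta(h)$ is the mean of $h/(h+\la_i)$ under these weights. Theorem~\ref{thm:profile} therefore locates the small zeros: uniformly in $0<h\le1$,
$$\frac1{N^2}\sum_{\la_i>h}\frac1{\la_i}=1-\Big(1-\frac{3\log(1/h)}{4\pi\be}\Big)_+^{1/3}+o(1).$$
For the numbers $\be\la(k)$ in~\eqref{eq:rooted}, and $N\to\infty$, the same sum is $\log(1/h)/(4\pi\be)+o(1)$. The product formula for rooted forests thus gives the first order term of the formula for unrooted ones.\\

\noindent\textbf{Conjecture for the size of the tree containing a given vertex.}\\
Theorem~\ref{thm:profile} suggests that a box of side $L_s$, for $0<s<1/3$, typically meets exactly one tree in a positive fraction of its vertices, and that this fraction is $(1-3s)^{1/3}$. We have not proved the uniqueness of this tree, and we leave the corresponding limit law open.

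\begin{conj}
As $\be\to\infty$ with $N\geq e^{3\be}$, the variable $\log|T_0|/(4\pi\be)$ converges in law to the distribution on $[0,1/3]$ with density $(1-3s)^{-2/3}$.
\end{conj}

Our estimates also do not identify the factor $e^{o(\be)}$ in the correlation length, which the perturbative analysis of~\cite{CJSSS} predicts to be of the order of a power of $\be$.

\begin{thebibliography}{99}

\bibitem{BCH}
R.~Bauerschmidt, N.~Crawford and T.~Helmuth.
\newblock Percolation transition for random forests in $d\geq3$.
\newblock {\em Invent. Math.}, 237:445--540, 2024.

\bibitem{BCHS}
R.~Bauerschmidt, N.~Crawford, T.~Helmuth and A.~Swan.
\newblock Random spanning forests and hyperbolic symmetry.
\newblock {\em Comm. Math. Phys.}, 381:1223--1261, 2021.

\bibitem{Bernardi}
O.~Bernardi.
\newblock On the spanning trees of the hypercube and other products of graphs.
\newblock {\em Electron. J. Combin.}, 19(4), 2012. ArXiv:1207.0896.

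\bibitem{BL}
H.J. Brascamp and E.H. Lieb.
\newblock On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation.
\newblock {\em J. Funct. Anal.}, 22:366--389, 1976.

\bibitem{CJSSS}
S.~Caracciolo, J.L. Jacobsen, H.~Saleur, A.D. Sokal and A.~Sportiello.
\newblock Fermionic field theory for trees and forests.
\newblock {\em Phys. Rev. Lett.}, 93:080601, 2004.

\bibitem{CSS}
S.~Caracciolo, A.D. Sokal and A.~Sportiello.
\newblock Grassmann integral representation for spanning hyperforests.
\newblock {\em J. Phys. A}, 40:13799--13835, 2007.

\bibitem{DHY}
J.~Ding, F.~Huang and P.~Yang.
\newblock Exponential decay for the two-dimensional Heisenberg model, 2026.
\newblock ArXiv:2611.04908.

\bibitem{Dykhne}
A.M. Dykhne.
\newblock Conductivity of a two-dimensional two-phase system.
\newblock {\em Sov. Phys. JETP}, 32:63--65, 1971.

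\bibitem{HH}
N.~Halberstam and T.~Hutchcroft.
\newblock Uniqueness of the infinite tree in low-dimensional random forests, 2023.
\newblock ArXiv:2302.12224.

\bibitem{LL}
J.~Leake and A.~Li.
\newblock Beyond the Bochner method: optimal spectral gaps for block dynamics of spin systems like the $O(N)$ model, 2026.
\newblock ArXiv:2611.05228.

\bibitem{LW}
G.~Letac and J.~Weso{\l}owski.
\newblock Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral.
\newblock {\em J. Multivariate Anal.}, 175:104559, 2020.

\bibitem{LS}
E.H. Lieb and A.D. Sokal.
\newblock A general Lee--Yang theorem for one-component and multicomponent ferromagnets.
\newblock {\em Comm. Math. Phys.}, 80:153--179, 1981.

\bibitem{Adjacent}
Negative correlation for spanning forests.
\newblock Preprint, 2026. ArXiv:2612.21051.

\bibitem{OpenAI}
OpenAI.
\newblock Sharp mass bounds for the two-dimensional $O(4)$ model.
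\newblock Preprint, 2026. Available at github.com/openai/math.

\bibitem{Polyakov}
A.M. Polyakov.
\newblock Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang--Mills fields.
\newblock {\em Phys. Lett. B}, 59:79--81, 1975.

\bibitem{Prekopa}
A.~Pr\'ekopa.
\newblock On logarithmic concave measures and functions.
\newblock {\em Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem{STZ}
C.~Sabot, P.~Tarr\`es and X.~Zeng.
\newblock The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs.
\newblock {\em Ann. Probab.}, 45:3967--3986, 2017.

\bibitem{SZ}
C.~Sabot and X.~Zeng.
\newblock A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs.
\newblock {\em J. Amer. Math. Soc.}, 32:311--349, 2019.

\end{thebibliography}

\end{document}
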